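\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[T1]{fontenc}

\newenvironment{paragr}[1][]{\par\medskip\refstepcounter{subsubsection}\noindent\textbf{\thesubsubsection. #1} }{\par}
\newtheorem{theorem}{Theorem}[subsubsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Int}{Int}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ago}{\mathfrak{a}}
\newcommand{\bgo}{\mathfrak{b}}
\newcommand{\ngo}{\mathfrak{n}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Hc}{\mathcal{H}}
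\newcommand{\pc}{\mathcal{P}}
\newcommand{\rc}{\mathcal{R}}
\newcommand{\tc}{\mathcal{T}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\bg}{\langle}
\newcommand{\bd}{\rangle}

\title{A spectral expansion for all Galois symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E/F$ be a quadratic extension of number fields, $G'$ any connected reductive $F$-group and $G=\Res_{E/F}G'_E$. We obtain the spectral expansion of the theta series of $G/G'$. It is a sum of integrals of smooth relative characters, formed with discrete Eisenstein series and intertwining periods. The case $G'=\GL_n$ is a theorem of Chaudouard. No hypothesis on $G'$ is needed when the expansion is summed with a smooth cut-off in the infinitesimal character. It converges absolutely when $G'_E$ is a general linear, symplectic or quasi-split special orthogonal group, in particular for the space of Hermitian forms. For this we prove polynomial bounds for the discrete Eisenstein series of these groups on the imaginary axis.
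\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivations}

\begin{paragr}[The problem.] --- Let $E/F$ be a quadratic extension of number fields and $\A$ the ring of ad\`eles of $F$. Let $G'$ be a connected reductive $F$-group, $G=\Res_{E/F}G'_E$, and $\iota$ the Galois involution of $G$. The map $x\mapsto x\iota(x)^{-1}$ identifies $G/G'$ with $S=\{s\in G\mid s\iota(s)=1\}$. Jacquet \cite{Jac} asked for the spectral decomposition of the theta series $\sum_{s\in S(F)}\Phi(g^{-1}s\iota(g))$, where $\Phi$ is a Schwartz function on $S(\A)$. This decomposition underlies the spectral side of every relative trace formula built on $S$.

Only finitely many $G(F)$-orbits contribute to the series, and the stabilizer of a rational point is again an $F$-form of $G'_E$. So the problem is to expand
\[
J(g,f)=\int_{[G']}K_f(g,h)\,dh,\qquad K_f(x,y)=\sum_{\gamma\in G(F)}f(x^{-1}\gamma y),
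\]
for $g\in G(\A)$ and a Schwartz function $f$ on $G(\A)$. Here $[G']=G'(F)\backslash G'(\A)$.
\end{paragr}

\begin{paragr}[Earlier work.] --- For $G'=\GL_n$ the problem was solved by Chaudouard \cite{Cha}, after certain regular cuspidal data had been treated in \cite{BCZ}. His proof uses the M\oe glin--Waldspurger description of the discrete spectrum to control exponents, to compute periods of residual Eisenstein series, and to bound Eisenstein series. For general $G'$, the period was regularized in \cite{JLR,LR}, and Lapid and Rogawski computed it on cuspidal Eisenstein series. Lapid \cite{Lap06} expanded Jacquet's relative trace formula, in which only the generic spectrum appears.

More recently, Boisseau \cite{Boi} obtained the expansion for the Rankin--Selberg variety. Chaudouard and Chen \cite{CC} studied generic distinction of induced representations for symmetric spaces, which is the local question behind the vanishing of regularized periods. To our knowledge, the expansion of $J(g,f)$ in arbitrary rank was not known for other Galois pairs, even for unitary groups.
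\end{paragr}

\subsection{Statement of the main results}

\begin{paragr} Let $\rc$ be the set of groups $R=\Res_{E/F}R'_E$, where $R'$ is a standard parabolic subgroup of $G'$. For $R\in\rc$ and a standard parabolic subgroup $P=MN\subset R$ of $G$ we put
\[
\bgo_P^R=\{\la\in\ago_P^*\mid \la \text{ vanishes on }\ago_{R'}\}.
\]
We call two discrete automorphic representations of $M(\A)$, trivial on $A_M^\infty$, equivalent if they have the same infinitesimal character and are isomorphic at each finite place of $F$ that splits in $E$. For a class $\oo$, let $\Ac_{P,\oo}$ be the space of smooth automorphic forms induced from the members of $\oo$. It carries the representations $I(\la)$ and the Eisenstein series $E(g,\ph,\la)$.
\end{paragr}

\begin{paragr}[Intertwining periods.]\label{S:defJ} --- Let $\Om_P^R$ be the open set of $x\in M_R$ such that $x^{-1}(P\cap M_R)x$ is opposite to its image under $\iota$. For $\gamma\in\Om_P^R(F)$ the group $M_{R'}\cap\gamma^{-1}P\gamma$ is reductive. We say that $P$ is \emph{elliptic in $R$} if $\Om_P^R$ is not empty and these groups have split centre $A_{R'}$. In that case we set
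\begin{equation}\label{eq:defJ}
J^R(\ph,\la)=\int_{[G']^1_{R'}}\ \sum_{\gamma\in (P\cap M_R)(F)\backslash\Om_P^R(F)}\ph_\la(\gamma h)\,dh,\qquad \ph\in\Ac_{P,\oo},
\end{equation}
where $[G']^1_{R'}$ is the subset $H_{R'}=0$ of $M_{R'}(F)N_{R'}(\A)\backslash G'(\A)$. We shall see that \eqref{eq:defJ} converges on an open set of $\la\in\ago_{P,\CC}^*$ and continues meromorphically.
\end{paragr}

\begin{paragr}[Relative characters.] --- For generic $\la\in i\bgo_P^R$ we put
\begin{equation}\label{eq:defJc}
\Jc^R_{P,\oo}(g,f,\la)=\sum_\ph E(g,I(\la,f)\ph,\la)\,\overline{J^R(\ph,\la)},
\end{equation}
where $\ph$ runs over an orthonormal basis of $\Ac_{P,\oo}$ adapted to the $K$-types. The series converges, and its sum extends to a smooth function on $i\bgo_P^R$ (\S\,\ref{S:family}).
\end{paragr}

\begin{paragr}[Main theorems.] --- Let $z_1,\dots,z_r$ be generators of the centre of the enveloping algebra of $\mathfrak g_\infty$ whose Harish-Chandra images are homogeneous. Put $\om=1+\sum z_i^*z_i$. For imaginary $\la$ it acts in $I(\la)$ on $\Ac_{P,\oo}$ by a number $\om(\oo,\la)\geq1$, which measures the size of the infinitesimal character. Let
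\[
c_P^R=|\pc^{G'}(M_{R'})|^{-1}\,|\pc^{M_R}(M)|^{-1},
\]
where $\pc^L(M)$ is the set of parabolic subgroups of $L$ with Levi factor $M$. The sums below are over the triples $(R,P,\oo)$ with $R\in\rc$ and $P$ elliptic in $R$.

\begin{theorem}\label{thm:A}
Let $G'$ be any connected reductive group. Let $\beta\in C_c^\infty(\RR)$ be equal to $1$ near $0$. For every $q>0$ we have, as $X\to+\infty$,
\[
J(g,f)=\sum_{(R,P,\oo)}c_P^R\int_{i\bgo_P^R}\beta\Big(\frac{\om(\oo,\la)}X\Big)\Jc^R_{P,\oo}(g,f,\la)\,d\la+O(X^{-q}).
\]
For each $X$ the sum is finite and the integrands have compact support.
\end{theorem}

\begin{theorem}\label{thm:B}
Assume that $G'_E$ is $\GL_n$, $\mathrm{Sp}_{2n}$ or a quasi-split $\mathrm{SO}_n$. Then
\[
J(g,f)=\sum_{(R,P,\oo)}c_P^R\int_{i\bgo_P^R}\Jc^R_{P,\oo}(g,f,\la)\,d\la,
\]
and the right-hand side converges absolutely.
\end{theorem}

The group $G'$ itself need not be quasi-split. For $G'=\GL_n$ we recover the main theorem of \cite{Cha}, whose powers of $2$ are absorbed in our measures. If $G'$ is a unitary group for $E/F$, then $M_R$ has blocks $(n_1,\dots,n_k,m,n_k,\dots,n_1)$, where $\sum n_i$ is at most the Witt index. The elliptic $P$ are those obtained by subdividing the middle block.

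The symplectic and orthogonal cases of theorem \ref{thm:B} use the endoscopic classification \cite{Art13,AGIKMS}. Its last input, the twisted weighted fundamental lemma, is the subject of the preprint \cite{HD}. Theorem \ref{thm:A} and the case $G'_E=\GL_n$ do not depend on it.

We do not prove absolute convergence for the remaining groups, such as the exceptional ones. We reduce it to property (B) of \S\,\ref{S:B}, which does not involve $\iota$. Our verification of (B) needs zero-free regions for $L$-functions, and these are not available in general.
\end{paragr}

\subsection{Bounds for discrete Eisenstein series}

\begin{paragr} The following estimate is the analytic input of theorem \ref{thm:B}.

\begin{theorem}[see propositions \ref{prop:Eis} and \ref{prop:classical}]
For the groups of theorem \ref{thm:B}, discrete Eisenstein series of fixed level and their derivatives in $\la$ are bounded on the imaginary axis by a polynomial in $\la$, the infinitesimal character and the $K_\infty$-type.
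\end{theorem}

For $\GL_n$ this is due to Lapid \cite{Lap06,Lap13} for cuspidal data and to Chaudouard \cite{Cha} in general. Like them we pass through truncated norms. In place of the exact inner product formula of \cite{Cha} we use Arthur's asymptotic formula, and we absorb its error term by monotonicity. Intertwining operators at shifted points never occur.
\end{paragr}

\subsection{About the proof of the main theorem}

\begin{paragr} As in \cite{Lap11,Cha}, we integrate a truncated period against a wave packet and let the truncation parameter go to infinity. Four arguments replace the classification of the discrete spectrum.

First, the truncated period satisfies differential equations in the truncation parameter, and these determine its principal part. Second, we identify the regularized period with \eqref{eq:defJ} by testing both on vectors supported in the open orbit at one place. This extends the argument of Bernstein given in \cite[p.~208]{JLR}. Third, a polar hyperplane of a regularized period produces two involutions, and their product is the reflection in that hyperplane. So the pole cancels in the relative character. For $\GL_n$ this cancellation was found in \cite{Cha} by an explicit analysis.

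Finally, the period is continuous on the Harish-Chandra Schwartz space of \cite{Lap13}, and smooth functions of $\om$ act on that space. So only bounded spectral parameters have to be considered. Spectral cut-offs serve a similar purpose in \cite{Art82b}.
\end{paragr}

\subsection{Organization of the paper}

\begin{paragr} Section \ref{sec:prelim} fixes the notations. Section \ref{sec:Eis} contains the bounds for Eisenstein series and is not needed for theorem \ref{thm:A}. Truncated and regularized periods are studied in section \ref{sec:periods}, intertwining periods in section \ref{sec:inter}, and relative characters in section \ref{sec:rel}. The two main theorems are proved in section \ref{sec:spec}.
\end{paragr}

\section{Preliminaries}\label{sec:prelim}

\subsection{General notations}

\begin{paragr} We use Arthur's notations, with a prime for the objects attached to $G'$. Fix a minimal parabolic subgroup $P_{0'}$ of $G'$ and a maximal split torus $A_{0'}\subset P_{0'}$. Choose a minimal parabolic subgroup $P_0\subset\Res_{E/F}(P_{0'})_E$ of $G$ and a maximal split torus $A_0\subset P_0$ containing $A_{0'}$. The maximal compact subgroups $K\subset G(\A)$ and $K'\subset G'(\A)$ are in good position; no compatibility between them is required.

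We fix an inner product on $\ago_0$ invariant under all automorphisms $\Int(\gamma)$ and $\Int(\gamma)\circ\iota$, with $\gamma\in G(F)$, that preserve $A_0$. Subspaces of $\ago_0$ carry the Euclidean measure, and their unitary duals carry the dual measure. Subscripts and superscripts on vectors and linear forms denote the usual orthogonal projections. For $R\in\rc$, the space $\ago_{R'}$ is the $\iota$-fixed part of $\ago_R$, and its open chamber lies in that of $\ago_R$. Since $\ngo_R=\ngo_{R'}\otimes E$, the torus $A_{0'}$ has the same roots in $G$ and in $G'$, and
\begin{equation}\label{eq:rho}
\rho_R=2\rho_{R'}\quad\text{on }\ago_{R'}.
\end{equation}

We fix Haar measures on $G(\A)$ and $G'(\A)$ and give volume $1$ to adelic quotients of unipotent groups. This determines measures on $[G]_P=M(F)N(\A)\backslash G(\A)$ and on the fibres of $H_P$, and likewise for $G'$. The fibre over $0$ is $[G]_P^1$. We write $\|\cdot\|$ for a height, and $\|\cdot\|_P$ for the induced height on $[G]_P$.
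\end{paragr}

\begin{paragr}[Weyl groups.] --- Let $P,Q\subset R$ be standard. Let $W^R(P;Q)$ be the set of minimal representatives $w$ of $W^Q\backslash W^R/W^P$ such that $wMw^{-1}\subset M_Q$. For such $w$, let $Q_w\subset Q$ be the standard parabolic subgroup with Levi factor $wMw^{-1}$. The subset where $wMw^{-1}=M_Q$ is $W^R(P,Q)$. A superscript $G$ is omitted.
\end{paragr}

\subsection{Automorphic forms}

\begin{paragr}\label{S:aut} Fix a level, that is a normal open subgroup $K_0$ of the finite part of $K$. Let $\tc_N([G]_R)$ be the Fr\'echet space of smooth $K_0$-invariant functions on $[G]_R$ all of whose derivatives are $O(\|x\|_R^N)$. On a Siegel set put $\Xi(x)=e^{\bg\rho_0,H_0(x)\bd}$ and $\sigma(x)=1+\|H_0(x)\|$. Then $\Xi^2\sigma^{-n}$ is integrable for large $n$. A discrete automorphic form is $O(\Xi\sigma^{-n})$ on $[G]^1$ for every $n$ \cite[I.4.1 and I.4.11]{MWbook}.

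Let $\nu_\oo$ be the infinitesimal character of the class $\oo$. For imaginary $\la$, the number $\om(\oo,\la)$ is bounded below by a multiple of $1+\|\nu_\oo\|^2+\|\la\|^2$, and above by a multiple of a power of it. Let $C_K$ be the Casimir operator of $K_\infty$, and $\la_\tau\geq0$ its eigenvalue on a $K_\infty$-type $\tau$. We put
\[
\Nc=\om(\oo,\la)+\la_\tau .
\]
A quantity is \emph{polynomially bounded} if it is $O(\Nc^c)$. Here $c$ and the implied constant may depend on $K_0$ and on the differential operators involved, but not on $(\oo,\tau,\la)$. The value of $c$ may change from line to line.

By \cite[\S\,6]{Mul} (see also \cite[\S\,3.2]{Cha}), the dimension of $\Ac_{P,\oo}^{\tau,K_0}$ is polynomially bounded, and for large $q$
\begin{equation}\label{eq:Muller}
\sum_{\oo:\ \Ac_{P,\oo}^{K_0}\neq0}\om(\oo,0)^{-q}<\infty .
\end{equation}
\end{paragr}

\begin{paragr}[Eisenstein series.]\label{S:Eis} --- Let $P\subset R$ be standard and put $\ph_\la=e^{\bg\la,H_P(\cdot)\bd}\ph$. The Eisenstein series $E^R(\ph,\la)$ and the operators $M(w,\la)$ are meromorphic families of continuous maps on $\Ac_{P,\oo}^{K_0}$. Locally in $\la$, the former takes values in some $\tc_N([G]_R)$. Both are holomorphic near $i\ago_P^*$, the operators $M(w,\la)$ are unitary on $i\ago_P^*$, and
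\begin{equation}\label{eq:FE}
E^R(M(w,\la)\ph,w\la)=E^R(\ph,\la),\qquad w\in W^R(P,P_1).
\end{equation}
See \cite{MWbook}, and \cite{Lap08,BL} for smooth vectors.

Exponents are always normalized by $\rho$. For standard $Q\subset R$ and generic $\la$, the constant term formula \cite[lemma 6.10]{BL} has the shape
\begin{equation}\label{eq:CT}
E^R(\ph,\la)_Q=\sum_{w\in W^R(P;Q)}E^Q(M(w,\la)\ph,w\la)+\text{remainder}.
\end{equation}
The exponents of the remainder along $Q$ are of the form $(w(\la+\nu))_Q$. Here $w$ is one of the other minimal representatives, and $\nu$ is an exponent of $\ph$ along the proper parabolic subgroup $M\cap w^{-1}Qw$ of $M$. By square integrability, $\Re\nu$ is a combination with negative coefficients of the simple roots of that subgroup. The element $w$ sends these roots to roots in $N_Q\cap M_R$. Hence
\begin{equation}\label{eq:neg}
\Re\bg w\nu,Y\bd<0\quad\text{if } Y\in\ago_Q \text{ and }\bg\al,Y\bd>0\text{ for all }\al\in\Delta_Q^R .
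\end{equation}
All $\ph\in\Ac_{P,\oo}$ have the same infinitesimal character. So the $\nu$ lie in a list that depends only on $\oo$, and $\|\nu\|\ll\|\nu_\oo\|$. The length of this list and the multiplicities of all exponents are bounded in terms of $G$.
\end{paragr}

\subsection{Polynomial exponentials}

\begin{paragr} We shall use the following elementary lemma; compare \cite[lemma 3]{Lap11}.

\begin{lemma}\label{lem:ODE}
Fix $d,k\geq1$ and $\eps>0$. Let $v$ solve $\prod_{j\leq d}(\partial_t-m_j)v=0$, where $|m_j|\leq X$ and $X\geq1$. Assume $|v|\leq1$ on $[0,1]$.
\begin{enumerate}
\item We have $v^{(k)}(0)\ll X^k$.
\item Suppose that each $m_j$ is either imaginary or has real part at most $-\eps$. Let $v^-$ be the part of $v$ with exponents of the second kind. Then $v^-(t)\ll X^ce^{-\eps t/2}$ for $t\geq0$.
\end{enumerate}
The constants depend only on $d,k,\eps$.
\end{lemma}

\begin{proof}
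Rescaling $t$ reduces 1 to the case $X=1$, where it follows by compactness. In 2 we have $v^-=q(\partial_t)v$ for a polynomial $q$ given by B\'ezout's identity. Its coefficients are $O(X^c)$, since the relevant resultant is bounded below. So the first $d$ derivatives of $v^-$ at $0$ are $O(X^c)$. We conclude by solving the first order equations one after the other.
\end{proof}

Suppose that $v$ and the $m_j$ depend holomorphically on a parameter. By assertion 1, the difference quotients of $v$ converge locally uniformly in the parameter. So the derivatives of $v$ are holomorphic as well.
\end{paragr}

\begin{paragr}[Division.]\label{S:division} --- Let $\ell$ be a fixed product of non-zero real linear forms, and $h$ a smooth function on $i\ago_P^*$. By Taylor's formula, each derivative of $h$ at $\la$ is bounded by finitely many derivatives of $\ell h$ on a ball of fixed radius around $\la$.
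\end{paragr}

\section{On discrete Eisenstein series}\label{sec:Eis}

\subsection{From intertwining operators to Eisenstein series}

\begin{paragr}\label{S:B} We say that $G$ has \emph{property} (B) if the following two conditions hold at each level.
\begin{itemize}
\item[(B1)] The real parts of the exponents of the forms in all the spaces $\Ac_{P,\oo}^{K_0}$ lie in a finite set.
\item[(B2)] On $i\ago_P^*$, each derivative in $\la$ of $M(w,\la)$ has polynomially bounded norm on $\Ac_{P,\oo}^{\tau,K_0}$.
\end{itemize}

\begin{proposition}\label{prop:Eis}
Assume (B). There is $N$ with the following property. For each differential operator $D$ with constant coefficients on $i\ago_P^*$, each continuous semi-norm on $\tc_N([G]_R)$ is polynomially bounded on the functions $DE^R(\ph,\la)$, where $\la\in i\ago_P^*$ and $\ph$ is a unit vector of $\Ac_{P,\oo}^{\tau,K_0}$.
\end{proposition}

\begin{proof}
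Let $\La^t$ be Arthur's truncation operator for $R$ with parameter $tT$. Here $T\in\ago_0^R$ is fixed, dominant and regular, and $t\geq t_0$. Put
\[
e(t,\la,\la')=\int_{[G]_R^1}\La^tE^R(\ph,\la)\,\overline{E^R(\ph,\la')} .
\]
This is a polynomial exponential in $t$; see \cite{Art82}, or the first step of the proof of lemma \ref{lem:diff} below. Its exponents are among the numbers $\bg w(\la+\nu)+\overline{w'(\la'+\nu')},T_Q\bd$, in the notation of \S\,\ref{S:Eis}, with $\nu=0$ when $w\in W^R(P;Q)$. By \eqref{eq:neg} and (B1), they are imaginary or have real part at most $-\eps$, where $\eps>0$ does not depend on $\oo$. Write $e=e^m+e^-$ accordingly. Arthur's asymptotic formula \cite[corollary 9.2]{Art82} identifies the first part:
\[
e^m(t,\la,\la')=\sum_{P_1\subset R}\ \sum_{w,w'\in W^R(P,P_1)}\bg M(w,\la)\ph,M(w',\la')\ph\bd\,\frac{e^{t\bg w\la-w'\la',T\bd}}{\theta_{P_1}^R(w\la-w'\la')}.
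\]
This function is smooth in $(\la,\la')$.

Apply $D$ in $\la$ and its conjugate in $\la'$, and set $\la'=\la$. We obtain
\[
e(t):=\|\La^tDE^R(\ph,\la)\|^2=e^m(t)+e^-(t),
\]
with the same exponents and with bounded multiplicities. By (B2) and \S\,\ref{S:division}, we have $e^m(t)\ll\Nc^c(1+t)^c$.

The $\La^t$ are self-adjoint projections, and $\La^{t'}\La^t=\La^t$ for $t'\geq t$ by \cite[lemma 1.1]{Art80}. So $e(t)$ is non-negative and non-decreasing. Lemma \ref{lem:ODE}, applied on $[t_0,t_0+1]$, gives for $t\geq t_0+1$
\[
e(t_0+1)\leq e(t)\leq C\Nc^c(1+t)^c+C\Nc^ce^{-\eps t/2}\,e(t_0+1).
\]
For some $t\ll1+\log\Nc$ the coefficient of $e(t_0+1)$ on the right is at most $1/2$. Hence $e(t_0+1)$ is polynomially bounded, and $e(t)\ll\Nc^c(1+t)^c$ for all $t$.

By equivariance under $A_R^\infty$, it suffices to bound our functions at points $x$ with $H_R(x)=0$. If $t$ is a large multiple of $1+\log\|x\|_R$, then $\La^t$ acts as the identity on a neighbourhood of $x$ of fixed size. So we have local $L^2$-bounds for all the $DE^R(\ph,\la)$. The Laplacian formed with the Casimir operators of $G_\infty$ and $K_\infty$ is elliptic. It acts on $E^R(\ph,\la)$ by a polynomial in $\la$ with polynomially bounded coefficients. Elliptic regularity and the Sobolev inequality \cite[key lemma]{Ber} finish the proof.
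\end{proof}
\end{paragr}

\subsection{Bounds for intertwining operators of classical groups}

\begin{paragr} This subsection is devoted to the following result.

\begin{proposition}\label{prop:classical}
If $G'_E$ is $\GL_n$, $\mathrm{Sp}_{2n}$ or a quasi-split $\mathrm{SO}_n$, then $G$ has property (B).
\end{proposition}

We follow the method used for $\GL_n$ in \cite{MS,Lap13}. The transfer to $\GL_n$ was used in \cite{FL} to bound the normalizing factors on average.
\end{paragr}

\begin{paragr}[Known facts.] --- We work over $E$, and $v$ denotes a place of $E$. A split $\mathrm{SO}_2$ is counted as $\GL_1$.
\begin{itemize}
\item[(a)] A discrete representation $\pi$ of $M$ has a parameter $\psi$, made of terms $\kappa\boxtimes[b]$ (\cite{MW}, \cite[theorem 1.5.2]{Art13}). Here $\kappa$ is unitary cuspidal on a general linear group, and $[b]$ is the $b$-dimensional representation of $\mathrm{SL}_2$. Each $\psi_v$ is the twist by some $x\in\ago_{M_1}^*$ of a bounded parameter $\psi_1$ of a Levi subgroup $M_1$. The representation $\pi_v$ is a subquotient of the induction of $\pi_1\otimes e^x$, for some $\pi_1$ in the packet of $\psi_1$. This $\pi_1$ is a product of unitary Speh representations and of a unitary representation $\pi_{\rm cl}$ of a classical group. The coordinates of $x$ have absolute value at most $\frac12-\delta$, where $\delta>0$ depends only on $G$ \cite[\S\,3]{MS}.
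\item[(b)] The infinitesimal character of $\pi_1$ (for $v$ infinite), or its extended cuspidal support (for $v$ finite), is that of $\psi_1$. If $\pi_v$ is unramified, then $\psi_v$ is unramified and gives its Satake parameter (\cite[\S\S\,4 and 6]{Moe}; see also \cite[lemma 4.1.1]{Tai}). So the analytic conductors of the $\kappa$ are polynomially bounded.
\item[(c)] The local intertwining operators for $\pi_1$, normalized by the Artin factors of $\psi_1$, are multiplicative. They are holomorphic and unitary on $i\ago_{M_1}^*$ (\cite[\S\S\,2.3 and 7.3]{Art13}, \cite[\S\,1]{AGIKMS}).
\item[(d)] The completed Rankin--Selberg, symmetric square and exterior square $L$-functions of the $\kappa$ have the Artin local factors \cite{CST} and the usual functional equation. They have at most simple poles, at $0$ and $1$ \cite{Grb}. Away from these they are bounded in vertical strips \cite{GS}.
\item[(e)] Remove from the finite part of such a Rankin--Selberg $L$-function its pole, if it has one. The inverse of the result is $O(C^c)$ for $\Re s\geq1-c'C^{-c}$, where $C$ is the analytic conductor at $s$ and $c,c'>0$ are constants (Brumley, see \cite[proposition 3.5]{Lap13}).
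\end{itemize}
\end{paragr}

\begin{paragr}[Exponents.] --- Let $\kappa_1|\cdot|^{s_1}\otimes\dots\otimes\kappa_k|\cdot|^{s_k}\otimes\pi_0$ occur in a cuspidal component of a form in $\pi$, with the $\kappa_i$ unitary. Compare the parameters of $\pi$ and $\pi_0$ at the unramified places. The Jacquet--Shalika theorem shows that the $\Re s_i$ are bounded half-integers. Every exponent is the restriction of a cuspidal one, so (B1) holds.
\end{paragr}

\begin{paragr}[The normalizing factor.] --- For (B2) we may take for $w$ an elementary symmetry. Up to a unitary operator and an exponential in $\la$, the operator $M(w,\la)$ depends on one variable $s$. It equals $r(s)\otimes_vN_v(s)$, where the normalization is by the factors of $\psi$. By Cauchy's formula, it suffices to show that each factor is holomorphic and polynomially bounded in a region $|\Re s|\leq c'\Nc^{-c}$.

Decompose the representations of $\mathrm{SL}_2$ that occur in $r(s)$. The quotients of $L$-functions telescope. Up to $\eps$-factors, whose conductors are bounded by (b), $r(s)$ becomes a product of boundedly many quotients $L(z-m)/L(1+z+m)$. Here $z\in\{s,2s\}$, the half-integer $m\geq0$ is bounded, and $L$ is one of the functions in (d). The functional equation replaces the numerator by $L^\vee(1-z+m)$. The possible poles at $z=m=0$ cancel.

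The finite parts are polynomially bounded above, by (d) and the Phragm\'en--Lindel\"of principle. Their inverses are polynomially bounded, by (e) and the identity $L(\kappa\times\kappa)=L(\kappa,\mathrm{Sym}^2)L(\kappa,\wedge^2)$. By (a), the arguments of the $\Gamma$-factors have real part bounded below by a positive constant, and Stirling's formula bounds their quotient. This settles $r(s)$.
\end{paragr}

\begin{paragr}[Holomorphy of the local operators.] --- We claim that $N_v(s)$ is holomorphic for $|\Re s|<\delta$. By (a), it suffices to show that the normalized operators for $\pi_1\otimes e^\mu$ are holomorphic when all coordinates satisfy $|\Re\mu_i|<\frac12$. By (c) we may work in corank one. For two Speh representations the variable is $\pm\mu_i\pm\mu_j$, and the operator is holomorphic when its real part exceeds $-1$ \cite[proposition I.10]{MW}.

There remains the case of a Speh representation twisted by $|\cdot|^z$, together with $\pi_{\rm cl}$. By (c) there is no pole with $\Re z=0$. So it suffices to show that every pole has $\Re z\in\frac12\ZZ$. For the inverse of the normalizing factor this is read off from $\psi_1$.

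For the unnormalized operator, embed both representations in representations induced from supercuspidal ones, or in principal series if $v$ is infinite. Let $e_i$ and $f_j$ be their real supercuspidal exponents if $v$ is finite. If $v$ is infinite, let them be the real parts of the coordinates of their infinitesimal characters at one complex embedding. By (b) all of them lie in $\frac12\ZZ$, and the $e_i$ are congruent modulo $\ZZ$. Now factor the operator into operators of corank one. At a pole, one of the numbers
\[
\Re z+e_i,\qquad \Re z+e_i\pm f_j,\qquad 2\Re z+e_i+e_j
\]
is zero (for $v$ finite) or an integer (for $v$ infinite). Hence $\Re z\in\frac12\ZZ$, and the claim follows.
\end{paragr}

\begin{paragr}[Bounds for the local operators.] --- Only finitely many $v$ matter, and they are determined by $K_0$. The operator $N_v(s)$ is unitary for imaginary $s$. Indeed its adjoint is the opposite operator, which is its inverse by (c).

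Its matrix coefficients on the vectors of level $K_0$ and type $\tau$ are rational functions of $q_v^{-s}$ or of $s$, whose degree $d$ is polynomially bounded. For finite $v$ this follows from \cite[IV.1.1]{Wal}, since only finitely many Bernstein components occur. For infinite $v$ it is known for the normalization by the Langlands parameter of $\pi_v$ \cite[appendix]{MS}. The two normalizations differ by a product of boundedly many quotients $(\Gamma_\RR(z+\al)/\Gamma_\RR(z+\al+1))^{\pm1}$ with $\al\ll\Nc$. This product has modulus $1$ on the axis. In the right half-plane it has $O(\Nc)$ zeros and poles and is asymptotic to a multiple of a power of $s$. By reflection it is rational of degree $O(\Nc)$.

Finally, let $h$ be a rational function of degree at most $d$, with $|h|\leq1$ on the axis and no pole in $|\Re s|<\delta$. For $\Re s\geq0$, the maximum principle gives $|h(s)|\leq\prod|s+\bar p|/|s-p|$, the product being over the poles with $\Re p>0$. The same argument applies on the left. Hence $h\ll1$ for $|\Re s|\leq\delta/2d$. The argument in the variable $q_v^{-s}$ is the same. This proves proposition \ref{prop:classical}.\hfill$\square$
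\end{paragr}

\section{Galois periods}\label{sec:periods}

\subsection{Truncated periods}

\begin{paragr} From now on $Q$ and $R$ belong to $\rc$, and $\Delta^R$ is the set of simple roots of $A_{0'}$ in $M_{R'}$. We fix $T_1\in\ago_{0'}^{G'}$ in the open chamber. For $\psi\in\tc_N([G]_R)$ and sufficiently regular $T\in\ago_{0'}$, the mixed truncation is
\[
\La_m^{T,R}\psi(h)=\sum_{Q\subset R}(-1)^{\dim\ago_{Q'}^{R'}}\sum_{\delta\in Q'(F)\backslash R'(F)}\hat\tau_{Q'}^{R'}(H_{Q'}(\delta h)-T)\,\psi_Q(\delta h).
\]
It decreases rapidly on the fibres of $H_{R'}$ in $[G']_{R'}$, continuously in $\psi$ and locally uniformly in $T$ (\cite[\S\,8]{LR}, \cite[\S\,3]{Zyd}). We denote by $u_R(\psi,T)$ its integral over the fibre $H_{R'}=T_{R'}$.

\begin{lemma}\label{lem:limit}
If $\psi\in\tc_N([G])$ is integrable on $[G']^1$, then $u_G(\psi,tT_1)\to\int_{[G']^1}\psi$ as $t\to+\infty$.
\end{lemma}

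\begin{proof}
Let $T=tT_1$. With the characteristic functions $F$ and $\sigma$ of \cite[\S\,6]{Art78} for $G'$, we have
\[
\La_m^{T}\psi(h)=\sum_{Q_1\subset Q_2}\ \sum_{\delta\in Q_1'(F)\backslash G'(F)}F^{Q_1'}(\delta h,T)\,\sigma_{Q_1'}^{Q_2'}(H_{0'}(\delta h)-T)\sum_{Q_1\subset Q\subset Q_2}(-1)^{\dim\ago_{Q'}^{G'}}\psi_Q(\delta h).
\]
The term $Q_1=Q_2=G$ is $F^{G'}(h,T)\psi(h)$, and its integral has the required limit. The other terms with $Q_1=Q_2$ vanish.

Let $Q_1\neq Q_2$. Let $x\in G'(\A)^1$ lie in the support of $F\sigma$ and in a Siegel set for $Q_1'$, and put $H=H_{0'}(x)-T$. Then $H^{Q_1'}$ has norm $O(t)$ and is a non-positive combination of the coroots of $\Delta^{Q_1}$. The numbers $\bg\al,H_{Q_1'}\bd$, for $\al\in\Delta^{Q_2}\setminus\Delta^{Q_1}$, are positive, and the largest of them dominates $\|H_{Q_1'}\|$ \cite[corollary 6.2]{Art78}. For the corresponding root $\al$ we get
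\[
\bg\al,H_{0'}(x)\bd\geq\bg\al,T\bd+\bg\al,H_{Q_1'}\bd\gg t+\|H_{0'}(x)\| .
\]
Group the $Q$ in pairs that differ by $\al$, and approximate by constant terms (\cite[I.2.10]{MWbook}, \cite[\S\,3.1]{Del}). The inner sum is then $O(e^{-r(t+\|H_{0'}(x)\|)})$ for every $r$. So the integral of this term tends to $0$.
\end{proof}
\end{paragr}

\begin{paragr}[Differential equations.] --- For $Q\subset R$, let $v_Q^R$ be the covolume in $\ago_{Q'}^{R'}$ of the lattice spanned by the projections of the simple coroots. Put
\[
D_Q^R=\frac1{v_Q^R}\prod_{\al\in\Delta^R\setminus\Delta^Q}\partial_{\al^\vee},\qquad
\vartheta_Q^R(\mu)=\frac1{v_Q^R}\prod_{\al\in\Delta^R\setminus\Delta^Q}\bg\mu_{Q'},\al^\vee\bd .
\]
For $\mu\in\ago_{0',\CC}^*$, define $Q(\mu)\subset R$ by $\Delta^{Q(\mu)}=\{\al\in\Delta^R\mid\bg\mu,\al^\vee\bd=0\}$.

\begin{lemma}\label{lem:diff}
Let $\psi$ be an automorphic form on $[G]_R$.
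\begin{enumerate}
\item The function $u_R(\psi,\cdot)$ is a polynomial exponential. Its degree is bounded in terms of $G$ and of the multiplicities of the exponents of $\psi$.
\item We have $D_Q^Ru_R(\psi,\cdot)=u_Q(\psi_Q,\cdot)$.
\item Let $\mu$ be an exponent of $u_R(\psi,\cdot)$ and $Q=Q(\mu)$. Then $\mu$ is the restriction to $\ago_{Q'}$ of an exponent of $\psi$ along $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the compactly supported function of \cite[\S\,2]{Art81}. Its defining identity gives, as in \cite[\S\,4.4]{Cha},
\begin{equation}\label{eq:var}
u_R(\psi,T+T')=\sum_{Q\subset R}\int_{\ago_{Q'}^{R'}}\Gamma_{Q'}^{R'}(Y,T')\,u_Q(\psi_Q,T+Y)\,dY,\qquad T'\in\ago_{0'}^{R'} .
\end{equation}
By \eqref{eq:rho}, the function $Y\mapsto u_Q(\psi_Q,T+Y)$ on $\ago_{Q'}$ is a polynomial exponential, and its exponents are restrictions of those of $\psi$ along $Q$. So 1 follows from \cite[lemma 2.2]{Art81}.

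For 2, take $T'=t\al^\vee$ with $t>0$. By homogeneity, the term $Q$ of \eqref{eq:var} is $O(t^{\dim\ago_{Q'}^{R'}})$. If this dimension is $1$, then $\Gamma_{Q'}^{R'}(\cdot,T')$ is the characteristic function of the segment from $0$ to $T'_{Q'}$. This segment is trivial unless $\Delta^Q=\Delta^R\setminus\{\al\}$. Differentiating at $t=0$ gives 2 in corank one, and iteration gives the general case.

Finally, let $Q=Q(\mu)$. The operator $D_Q^R$ is injective on the polynomial multiples of $e^\mu$, because $\vartheta_Q^R(\mu)\neq0$. So $\mu$ is an exponent of $u_Q(\psi_Q,\cdot)$. It lies in $\ago_{Q',\CC}^*$, and 3 follows.
\end{proof}
\end{paragr}

\subsection{Regularized periods of discrete Eisenstein series}

\begin{paragr}\label{S:reg} Let $P\subset R$ and $\ph\in\Ac_{P,\oo}$, and write $u(\la,T)=u_R(E^R(\ph,\la),T)$. By lemma \ref{lem:diff} and \S\,\ref{S:Eis}, the exponents of $u(\la,\cdot)$ belong to a list
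\[
\mu_i(\la)=(w(\la+\nu))_{Q'},\qquad i=(Q,w,\nu),\quad Q\subset R,
\]
and its degree is less than a constant $d$. This holds first for generic $\la$, and then by continuity wherever $E^R$ is regular. We call $i$ \emph{principal} if $w\in W^R(P;Q)$, in which case $\nu=0$.

Put $m_i(\la)=\bg\mu_i(\la),T_1^{R'}\bd$, and suppose $Q\neq R$. If $i$ is principal, $m_i$ is a non-zero real linear form. Otherwise $m_i$ has constant negative real part on $i\ago_P^*$, by \eqref{eq:neg}. In both cases $m_i$ is invariant under translation by $\ago_{R,\CC}^*$.

Assume that $m_i(\la)\neq0$ whenever $Q\neq R$. Then $\la_{R'}$ is not an exponent of any $u_Q$ with $Q\neq R$. By lemma \ref{lem:diff}, the coefficient of $e^{\bg\la,T_{R'}\bd}$ in $u(\la,T)$ is therefore a constant. This constant is the \emph{regularized period} $\pc^R(\ph,\la)$. For $T\in\ago_{0'}^{R'}$ we have
\begin{equation}\label{eq:Preg}
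\pc^R(\ph,\la)=\prod_{i:\ Q\neq R}\Big(1-\frac{\partial}{m_i(\la)}\Big)^{d}u(\la,T),
\end{equation}
where $\partial$ is the derivative along $T_1^{R'}$. So $\pc^R(\cdot,\la)$ is a meromorphic family of continuous linear forms. Its value depends only on the automorphic form $E^R(\ph,\la)$.

For $R=G$ this is the regularized period of \cite[\S\,8]{LR} and \cite[\S\,4]{Zyd}, which is invariant under $G'(\A)^1$. If $\la\in\bgo_{P,\CC}^G$, it is thus invariant under $G'(\A)$.
\end{paragr}

\begin{paragr}[The principal part.] --- For $\la$ near $i\ago_P^*$, let $u^m(\la,T)$ be the part of $u(\la,T)$ whose exponents are principal.

\begin{proposition}\label{prop:MS}
The function $u^m(\cdot,T)$ is holomorphic near $i\ago_P^*$. As $t\to+\infty$, the difference $(u-u^m)(\la,tT_1)$ tends to $0$ uniformly on compact subsets of $i\ago_P^*$. For generic $\la$,
\begin{equation}\label{eq:MS}
u^m(\la,T)=\sum_{Q\subset R}\ \sum_{w\in W^R(P;Q)}\pc^Q(M(w,\la)\ph,w\la)\,\frac{e^{\bg w\la,T_{Q'}\bd}}{\vartheta_Q^R(w\la)} .
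\end{equation}
The same holds if $\ph$ depends holomorphically on $\la$.
\end{proposition}

\begin{proof}
On $i\ago_P^*$, the number $\bg\mu_i(\la),T_1\bd$ is imaginary if $i$ is principal, and has constant negative real part otherwise. By B\'ezout's identity, $u^m=q_\la(\partial_{T_1})u$ for a polynomial $q_\la$ whose coefficients are holomorphic near $i\ago_P^*$. The first two assertions now follow from lemma \ref{lem:ODE}.

Let $\la$ be generic and imaginary. Let $\mu$ be imaginary and put $Q=Q(\mu)$. We compute the part of exponent $\mu$ of $u_Q(E^R(\ph,\la)_Q,\cdot)$ from \eqref{eq:CT}. The remainder does not contribute, by \eqref{eq:neg}. The term $w$ contributes only if $(w\la)_{Q'}=\mu$, and it then contributes $\pc^Q(M(w,\la)\ph,w\la)e^\mu$.

The operator $D_Q^R$ is injective on the polynomial multiples of $e^\mu$, and it multiplies $e^\mu$ by $\vartheta_Q^R(\mu)$. By lemma \ref{lem:diff}, the part of exponent $\mu$ of $u(\la,\cdot)$ is therefore the sum of these contributions divided by $\vartheta_Q^R(\mu)$. Since $\la$ is generic, $Q((w\la)_{Q'})=Q$ for every pair $(Q,w)$ in \eqref{eq:MS}. Summing over $\mu$ gives the formula.
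\end{proof}
\end{paragr}

\section{Intertwining periods}\label{sec:inter}

\subsection{Convergence}

\begin{paragr}[Rational points of $S$.] --- The sum in \eqref{eq:defJ} may involve infinitely many $M_{R'}(F)$-orbits. The next lemma treats them all at once.

\begin{lemma}\label{lem:count}
There is $c>0$ such that, for $g\in G(\A)$ and $X\geq2$, the set $Y$ of $s\in S(F)$ with $\|g^{-1}s\iota(g)\|\leq X$ has $O(X^c\,\Xi(g))$ elements.
\end{lemma}

\begin{proof}
By reduction theory we may assume $g=a=e^H$ with $H\in\ago_0$ dominant. If $s,s_0\in Y$, then $z=ss_0^{-1}\in G(F)$ satisfies $\|a^{-1}za\|\ll X^2$. Let $P=MN$ be the standard parabolic subgroup whose Levi factor has the simple roots $\al$ with $e^{\bg\al,H\bd}\leq X^C$.

If $C$ is large, then $z\in P(F)$. Otherwise $z$ moves the highest weight line attached to some simple root $\al$ outside $M$. The image of a highest weight vector then has a non-zero rational coordinate whose weight is lower by at least $\al$. The product formula gives $e^{\bg\al,H\bd}\ll X^{c}$ with $c$ independent of $C$, a contradiction.

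The $M$-component of $z$ has height $O(X^c)$, because $\|H^P\|\ll\log X$. There are $O(X^c)$ such elements of $M(F)$. So $Y$ meets $O(X^c)$ cosets $N(F)s_0$.

Fix one such coset, with $s_0\in Y$, and let $zs_0\in Y$ with $z\in N(F)$. The relation $zs_0\iota(zs_0)=1$ says that $Z=\log z$ satisfies $\Ad(s_0)\iota(Z)=-Z$. Moreover $\Ad(a^{-1})Z$ has height $O(X^c)$. Let $U$ be the set of these $Z$.

The space $\ngo(F)$ is an $E$-subspace of $\mathfrak g(F)$, and the map $\Ad(s_0)\circ\iota$ is antilinear on $\mathfrak g(F)$. Choose $j\in E^\times$ of trace zero. Then $(Z_1,Z_2)\mapsto Z_1+jZ_2$ is injective on $U\times U$. Its image consists of elements $Z\in\ngo(F)$ such that $\Ad(a^{-1})Z$ has height $O(X^c)$. Counting in each root coordinate, there are $O(X^ce^{\bg2\rho_0,H\bd})$ of these. Hence $|U|\ll X^c\,\Xi(a)$.
\end{proof}
\end{paragr}

\begin{paragr}[Descent.]\label{S:descent} --- The function
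\[
m\mapsto e^{-\bg\rho_R+\la_{R'},H_R(m)\bd}\int_{K'}\ph_\la(mk)\,dk
\]
on $M_R(\A)$ is a section induced from $\oo$, whose parameter is the projection of $\la$ to $\bgo_{P,\CC}^R$. By the Iwasawa decomposition, $\pc^R(\ph,\la)$ and $J^R(\ph,\la)$ are its regularized period and its intertwining period for the pair $(M_R,M_{R'})$. So in the proofs of this section we take $R=G$ and $\la\in\bgo_{P,\CC}^G$.

We write $\Om=\Om_P^G$ and $G'_x=G'\cap x^{-1}Px$. If $\Om$ is not empty, it has rational points and is geometrically a single $P\times G'$-orbit. The subgroup $P$ is then elliptic if and only if every character of $P$ trivial on $A_{G'}$ is trivial on $xG'_xx^{-1}$. This condition does not depend on the geometric point $x\in\Om$.

\begin{proposition}\label{prop:conv}
Let $P$ be elliptic in $R$. There is $\eps>0$ such that, for all large $r$, the integral \eqref{eq:defJ} converges absolutely and locally uniformly when the projection of $\Re\la$ to $\bgo_P^R$ lies within $\eps r$ of $r\rho_P^R$.
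\end{proposition}

\begin{proof}
After conjugating $G'$ by a suitable element of $\Om(F)$, we may assume that $\iota(M)=M$ and that $\iota(P)=M\bar N$ is opposite to $P$. Then $\iota$ acts by $-1$ on $\ago_P/\ago_{G'}$, and $x\in\Om$ if and only if $x\iota(x)^{-1}\in NM\bar N$. The points of $S\cap NM\bar N$ are written uniquely as $ny\iota(n)^{-1}$, with $n\in N$ and $y\in S_M=S\cap M$.

We may take $\la$ real. We replace $|\ph_\la|$ by the majorant
\[
\phi(nmk)=e^{\bg\la+\rho_P,H_P(m)\bd}\,(\Xi^M\sigma^{-l})(m^1),
\]
where $l$ is large and $m^1$ is the component of $m$ in $M(\A)^1$. This function is dominated by its convolution with a non-negative function of compact support. Unfolding that convolution bounds our integral by a multiple of
\[
\int_{A_{G'}^\infty P(F)\backslash G(\A)}\phi(x)\sum_{s\in(S\cap NM\bar N)(F)}1_C(x^{-1}s\iota(x))\,dx ,
\]
where $C\subset G(\A)$ is compact and bi-invariant under $K$ and $\iota(K)$ on the respective sides. By the Iwasawa decomposition, this equals
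\begin{equation}\label{eq:unfold}
\int_{A_{G'}^\infty M(F)\backslash M(\A)}\phi(m)\sum_{y\in S_M(F)}V(m^{-1}y\iota(m))\,dm,
\end{equation}
where $V(y)$ is the volume of the set of $n\in N(\A)$ with $ny\iota(n)^{-1}\in C$.

The cell $NM\bar N$ is the non-vanishing locus of a regular function $\mathsf d$ on $G$ with $\mathsf d(ny\bar n)=\det(\Ad(y)|_{\bar\ngo})$. On $C$ we have $|\mathsf d|_v\leq c_v$, with $c_v=1$ for almost all $v$. So on $C$ the height of $1/\mathsf d$ is $O(|\mathsf d|^{-1})$. The coordinates of $n$ and $y^{\pm1}$ are polynomials in those of $ny\bar n$ and in $1/\mathsf d$. Hence on the support of $V$ we have
\[
h\geq1,\qquad \|y\|\ll e^{ch},\qquad V(y)\ll e^{ch},\qquad\|H_P(y)\|\leq ch,
\]
where $h=\bg\rho_P,H_P(y)\bd+c_0$ and $c_0$ is a constant.

For $y'=m^{-1}y\iota(m)$ we have $H_P(y')=-2H_P(m)$ modulo $\ago_{G'}$. Take $\eps<1/2c$. Then, given $k$, we have for all large $r$
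\[
e^{\bg\la+\rho_P,H_P(m)\bd}V(y')\ll\|y'\|^{-k}e^{-\|H_P(y')\|}.
\]
By lemma \ref{lem:count} for $M$, the sum of $\|y'\|^{-k}$ over $y$ is $O(\Xi^M(m))$ if $k$ is large. So \eqref{eq:unfold} is bounded by a multiple of $\int_{\ago_P/\ago_{G'}}e^{-2\|H\|}dH\cdot\int_{[M]^1}(\Xi^M)^2\sigma^{-l}$, which is finite.
\end{proof}
\end{paragr}

\subsection{Comparison with regularized periods}

\begin{paragr} For cuspidal data the next theorem is due to Lapid and Rogawski \cite{LR}. For $G'=\GL_n$ it is due to Chaudouard \cite{Cha}, who takes residues of the cuspidal case.

\begin{theorem}\label{thm:P=J}
If $P$ is not elliptic in $R$, then $\pc^R(\ph,\la)=0$ identically. If $P$ is elliptic in $R$, then $J^R(\ph,\la)=\pc^R(\ph,\la)$ on the domain of proposition \ref{prop:conv}. In particular $J^R$ continues meromorphically.
\end{theorem}

\begin{proof}
Fix a finite place $v$ that splits in $E$, so that $G(F_v)=G'(F_v)\times G'(F_v)$. As a representation of $G(F_v)$, the space $\Ac_{P,\oo}$ with the action $I(\la)$ is a direct sum of copies of the representation induced from $\pi_v\otimes e^\la$. Here $\pi_v$ is the common component at $v$ of the members of $\oo$. The finitely many $G'(F_v)$-orbits on $P(F_v)\backslash G(F_v)$ define a filtration by support. We start it with the sections supported in $\Om(F_v)$.

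Suppose that the subquotient attached to the orbit of $x$ carries a non-zero invariant form. Write $x^{-1}Px=P_1\times P_2$, so that $G'_x=P_1\cap P_2$. Let $A$ be the split centre of a Levi factor of $P_1\cap P_2$. By Frobenius reciprocity, the form comes from a form on a Jacquet module of $\pi_v$, and this module has finite length. So the character $a\mapsto e^{\bg\la,H_P(xax^{-1})\bd}$ of $A(F_v)$ lies in a finite set that does not depend on $\la$.

We exclude a countable union of proper affine subspaces of $\bgo_{P,\CC}^G$. Then this can happen only if the character is trivial for all $\la\in\bgo_{P,\CC}^G$. Taking $\la=\rho_P$ gives $\rho_{P_1}+\rho_{P_2}=0$. So $P_1$ and $P_2$ are opposite, and $x\in\Om$. Letting $\la$ vary then shows that $P$ is elliptic, by the criterion of \S\,\ref{S:descent}. Since $\pc^G(\cdot,\la)$ is invariant, the first assertion follows.

Let $P$ be elliptic. Take a generic $\la$ in the domain of convergence, outside the excluded set, with $r$ so large that the Eisenstein series converges. We have just seen that an invariant form is zero if it vanishes on the sections supported in $\Om(F_v)$. Let $\ph$ be such a section. For $\gamma\in G(F)$ and $h\in G'(\A)$ we have $\ph(\gamma h)=0$ unless $\gamma\in\Om(F)$. So $E(h,\ph,\la)$ is the integrand of \eqref{eq:defJ}. By proposition \ref{prop:conv} and lemma \ref{lem:limit},
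\[
\lim_{t\to+\infty}u_G(E(\ph,\la),tT_1)=J^G(\ph,\la).
\]
When a polynomial exponential has a limit, that limit is its constant term, which here is $\pc^G(\ph,\la)$. So the invariant form $\pc^G-J^G$ is zero for these $\la$. By meromorphy it is zero for all $\la$.
\end{proof}

\begin{corollary}\label{cor:inv}
Suppose that $\pc^R$ does not vanish identically on $\Ac_{P,\oo}$. Then there is an involution $\iota_1=\Int(m)\circ\iota$, with $m\in M_R(F)$, that preserves $M$, has fixed space $\ago_{R'}$ in $\ago_P$, and carries $\oo$ to the contragredient class.
\end{corollary}

\begin{proof}
The subgroup $P$ is elliptic and $J^G\neq0$. So for some $\gamma\in\Om(F)$, the integral of $\ph_\la(\gamma h)$ over $G'_\gamma(F)\backslash G'(\A)^1$ is not zero. After a left translation by $P(F)$, we may assume that $\gamma^{-1}M\gamma$ is $\iota$-stable. Let $m=\gamma\iota(\gamma)^{-1}$. Then $M^{\iota_1}=\gamma G'_\gamma\gamma^{-1}$, which gives the assertion on $\ago_P$.

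The inner integral over $[G'_\gamma]^1$ is a non-zero continuous $M^{\iota_1}(\A)$-invariant form on some $\pi\in\oo$. At a split place, and in the complexified Lie algebra, $M^{\iota_1}$ is the diagonal of a product of two factors exchanged by $\iota_1$. So $\pi\circ\iota_1$ and $\pi^\vee$ have the same components at the split finite places and the same infinitesimal character.
\end{proof}
\end{paragr}

\section{Relative characters}\label{sec:rel}

\subsection{Cancellation of singularities}

\begin{paragr} A \emph{symmetric family} is a collection of holomorphic maps $\la\mapsto a_{P,\oo}(\la)\in\Ac_{P,\oo}^{K_0}$, defined near $i\ago_P^*$, such that
\[
M(w,\la)a_{P,\oo}(\la)=a_{P_1,w\oo}(w\la),\qquad w\in W(P,P_1).
\]

\begin{proposition}\label{prop:holo}
For a symmetric family, the functions $p^R_{P,\oo}(\la)=\pc^R(a_{P,\oo}(\la),\la)$ are holomorphic near $i\ago_P^*$.
\end{proposition}

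\begin{proof}
We use induction on $R$. For $T\in\ago_{0'}^{R'}$, proposition \ref{prop:MS} gives
\[
p^R_{P,\oo}(\la)=u^m(\la,T)-\sum_{Q\subsetneq R}\ \sum_{w\in W^R(P;Q)}p^Q_{Q_w,w\oo}(w\la)\,\frac{e^{\bg w\la,T_{Q'}\bd}}{\vartheta_Q^R(w\la)} .
\]
The functions $u^m$ and $p^Q_{Q_w,w\oo}$ are holomorphic. Each $\vartheta_Q^R(w\la)$ is a product of independent real linear forms in $\la$. So $p^R_{P,\oo}$ has at most simple poles, along finitely many linear hyperplanes.

Suppose that a hyperplane $\Hc$ is polar, and take residues along it. The left-hand side is then non-zero and does not depend on $T$. So there is a pair $(Q,w)$ such that $p^Q_{Q_w,w\oo}\neq0$ and such that $w\la$ vanishes on $\ago_{Q'}^{R'}$ for all $\la\in\Hc$. Thus $L=w^{-1}\ago_{Q'}^{R'}$ is the line in $\ago_P$ orthogonal to $\Hc$.

Corollary \ref{cor:inv} for $(R,P,\oo)$ gives an involution $\iota_1$ with fixed space $\ago_{R'}$ in $\ago_P$. The same corollary for $(Q,Q_w,w\oo)$ gives, after conjugation by $w^{-1}$, an involution $\iota_2$ with fixed space $\ago_{R'}\oplus L$. Both have the form $\Int(m)\circ\iota$ with $m\in M_R(F)$. Both preserve $M$, act on $\ago_P$ by isometries, and carry $\oo$ to the contragredient class.

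Hence $\iota_1\iota_2$ is conjugation by an element of $M_R(F)$ that normalizes $M$. It defines an element $s\in W^R(P,P)$ that fixes $\oo$ and acts on $\ago_P^*$ as the reflection in $\Hc$. By \eqref{eq:FE} and the symmetry of the family, $p^R_{P,\oo}(s\la)=p^R_{P,\oo}(\la)$. But a function invariant under the reflection in $\Hc$ cannot have a simple pole along $\Hc$. This is a contradiction.
\end{proof}
\end{paragr}

\begin{paragr}\label{S:family} From now on we fix $g$ and $f$, and a level $K_0$ under which $f$ is bi-invariant. Put
\begin{equation}\label{eq:a}
a_{P,\oo}(\la)=\sum_\ph\overline{E(g,I(-\bar\la,f)\ph,-\bar\la)}\ \ph ,
\end{equation}
where $\ph$ runs over orthonormal bases of the spaces $\Ac_{P,\oo}^{\tau,K_0}$. The operator $I(\la,f)$ sends the unit ball to a bounded set of smooth vectors, so the coefficients are locally bounded near $i\ago_P^*$. Replacing $f$ by $f*(1+C_K)^k$ multiplies them by $(1+\la_\tau)^k$. So they decrease rapidly in $\tau$, and \eqref{eq:a} is holomorphic with values in $\Ac_{P,\oo}^{K_0}$.

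This family is symmetric, by \eqref{eq:FE} and the unitarity of $M(w,\la)$. By theorem \ref{thm:P=J}, the function $p^R_{P,\oo}$ vanishes unless $P$ is elliptic in $R$. In that case the series \eqref{eq:defJc} converges for generic $\la\in i\bgo_P^R$, and
\begin{equation}\label{eq:J=p}
\Jc^R_{P,\oo}(g,f,\la)=\overline{p^R_{P,\oo}(\la)} .
\end{equation}
By proposition \ref{prop:holo}, the relative character is smooth on $i\bgo_P^R$.
\end{paragr}

\subsection{Bounds for relative characters}

\begin{paragr} We keep the family \eqref{eq:a}.

\begin{proposition}\label{prop:bound}
Assume (B). For every $q>0$ we have $p^R_{P,\oo}(\la)\ll\om(\oo,\la)^{-q}$, uniformly in $\oo$ and in $\la\in i\ago_P^*$.
\end{proposition}

\begin{proof}
Replacing $f$ by $f*\om^k(1+C_K)^k$ multiplies the coefficients of \eqref{eq:a} by $\om(\oo,\la)^k(1+\la_\tau)^k$. By proposition \ref{prop:Eis} for $G$, these coefficients and their derivatives in $\la$ are therefore $O(\Nc^{-q})$ for every $q$. By the same proposition for $R$, each derivative of $E^R(a_{P,\oo}(\la),\la)$ is $O(\om(\oo,\la)^{-q})$ in $\tc_N([G]_R)$.

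So the derivatives in $\la$ of $u(\la,T)=u_R(E^R(a_{P,\oo}(\la),\la),T)$ satisfy the same bound for $T$ in a compact set. By lemma \ref{lem:ODE}, so do their derivatives in $T$.

Now use \eqref{eq:Preg}. By (B1), the non-principal $m_i$ are bounded away from $0$ on $i\ago_P^*$, uniformly in $\oo$. Let $\ell$ be the product of the $m_i^d$ over the principal $i$ with $Q\neq R$. It is a product of real linear forms that does not depend on $\oo$. All derivatives of $\ell\,p^R_{P,\oo}$ are $O(\om(\oo,\la)^{-q})$ for every $q$. Since $p^R_{P,\oo}$ is smooth, we conclude by \S\,\ref{S:division}.
\end{proof}
\end{paragr}

\section{Spectral expansion}\label{sec:spec}

\subsection{The period of a wave packet}

\begin{paragr} Put $n_R=|\pc^{G'}(M_{R'})|$.

\begin{proposition}\label{prop:packet}
Let $b\in C_c^\infty(i\bgo_P^G)$ and $\psi=\int b(\la)E(a_{P,\oo}(\la),\la)\,d\la$. Then
\[
\lim_{t\to+\infty}u_G(\psi,tT_1)=\sum_{R\in\rc}\frac1{n_R}\sum_{w\in W(P;R)}\int_{i\bgo_{R_w}^R}b(w^{-1}\la)\,p^R_{R_w,w\oo}(\la)\,d\la .
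\]
\end{proposition}

\begin{proof}
Let $T=tT_1$, and denote by $I_{R,w}$ the integral on the right. By proposition \ref{prop:MS}, we may replace $u_G(\psi,T)$ by $\int b(\la)u^m(\la,T)\,d\la$. Fix a generic $\eta\in\bgo_P^G$. This integral is the limit of $\int b(\la)u^m(\la+\eps\eta,T)\,d\la$ as $\eps\to0^+$. For $\eps>0$ we may integrate \eqref{eq:MS} term by term, by proposition \ref{prop:holo}.

Fix a term $(R,w)$. Write $Y\in\ago_{R'}^{G'}$ as $\sum y_\al\al^\vee_{R'}$, the sum being over $\al\in\Delta^G\setminus\Delta^R$. Let $\chi(Y)$ be the product over these $\al$ of the following factors: $1_{y_\al\leq0}$ if $\bg w\eta,\al_{R'}^\vee\bd>0$, and $-1_{y_\al>0}$ otherwise. For $\mu=w(\la+\eps\eta)$ we have
\[
\frac{e^{\bg\mu,T_{R'}\bd}}{\vartheta_R^G(\mu)}=\int_{\ago_{R'}^{G'}}\chi(Y-T_{R'})e^{\bg\mu,Y\bd}\,dY .
\]
So the term equals $\int\chi(Y-T_{R'})e^{\eps\bg w\eta,Y\bd}h_\eps(Y)\,dY$, where
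\[
h_\eps(Y)=\int_{i\bgo_P^G} b(\la)\,p^R_{R_w,w\oo}(w(\la+\eps\eta))\,e^{\bg w\la,Y\bd}\,d\la .
\]
The functions $h_\eps$ decrease rapidly, uniformly for small $\eps\geq0$. On the support of the integrand we have $\bg w\eta,Y\bd\leq\bg w\eta,T_{R'}\bd$. So the limit in $\eps$ is $\int\chi(Y-T_{R'})h_0(Y)\,dY$.

As $t\to+\infty$, all the coordinates of $T_{R'}$ tend to $+\infty$. If $(w\eta)_{R'}$ lies in the open chamber of $R'$, the term therefore tends to $\int h_0$, which is $I_{R,w}$ by Fourier inversion. Otherwise it tends to $0$. So the limit we seek is the sum of the $I_{R,w}$ over the pairs $(R,w)$ that satisfy this condition.

This sum does not depend on $\eta$, the function $b$ is arbitrary, and the Lebesgue measures on distinct subspaces are mutually singular. Hence, for each subspace $U\subset\ago_P$, the partial sum over the pairs with $w^{-1}\ago_{R'}=U$ does not depend on $\eta$ either.

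Let $(R,w)$ be one of these pairs. The roots of $A_P$ cut $U$ into $n_R$ chambers, since $A_{R'}$ has the same roots in $G$ and in $G'$. The pair is counted precisely when the projection of $\eta$ to $U$ lies in one particular chamber. Averaging over one $\eta$ above each chamber gives it the weight $1/n_R$.
\end{proof}
\end{paragr}

\subsection{The spectral cut-off}

\begin{paragr} Let $[G]_\flat=A_{G'}^\infty G(F)\backslash G(\A)$. We define $\sigma\geq1$ on $[G]_\flat$ by taking $H_0$ modulo $\ago_{G'}$. After a convolution, we may assume that $\sigma$ is smooth and $K_0$-invariant, and that its derivatives of positive order are bounded. Let $\mathcal C$ be the space of smooth $K_0$-invariant functions $\Psi$ on $[G]_\flat$ for which all the semi-norms $\|\sigma^nu\Psi\|_{L^2}$ are finite. Here $n\geq0$, and $u$ is in the enveloping algebra.

By the Sobolev inequality \cite[key lemma]{Ber}, any $\Psi\in\mathcal C$ and its derivatives are $O(\Xi\sigma^{-n})$ for all $n$. On a Siegel set of $G'$ we have $\Xi\asymp e^{\bg2\rho_{0'},H_{0'}\bd}$, by \eqref{eq:rho}. So $\Psi\mapsto\int_{[G']^1}\Psi$ is a continuous linear form on $\mathcal C$.

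We define functions of $\om$ on $L^2([G]_\flat)$ through the spectral decomposition. They commute with $G(\A)$, and so the bounded ones preserve smooth vectors.

\begin{lemma}\label{lem:cutoff}
Let $\Psi\in\mathcal C$. Then $\beta(\om/X)\Psi\in\mathcal C$, and $\Psi-\beta(\om/X)\Psi=O(X^{-q})$ in $\mathcal C$ for every $q$.
\end{lemma}

\begin{proof}
Put $\Psi_s=e^{is\om}\Psi$ and $\sigma_\eps=\sigma/(1+\eps\sigma)$. The derivatives of positive order of $\sigma_\eps^n$ are $O(\sigma_\eps^{n-1})$, uniformly in $0<\eps\leq1$. We have $(\partial_s-i\om)(\sigma_\eps^n\Psi_s)=i[\sigma_\eps^n,\om]\Psi_s$. So Duhamel's formula gives, for finitely many $u$,
\[
\|\sigma_\eps^n\Psi_s\|\ll\|\sigma^n\Psi\|+\sum_u\int_{-|s|}^{|s|}\|\sigma_\eps^{n-1}(u\Psi)_{s'}\|\,ds' .
\]
We use induction on $n$ and let $\eps\to0$. It follows that each semi-norm of $\Psi_s$ grows at most polynomially in $s$.

Hence the operators $\gamma(\om/X)$, for $X\geq1$, are equicontinuous on $\mathcal C$ whenever the Fourier transform of $\gamma$ is bounded and decreases rapidly. This applies to $\gamma=\beta$, and to $\gamma(x)=(1-\beta(x))x^{-q}$ for integers $q\geq2$. For the latter function, $\Psi-\beta(\om/X)\Psi=X^{-q}\gamma(\om/X)\om^q\Psi$.
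\end{proof}
\end{paragr}

\subsection{Proof of the main theorems}

\begin{paragr}[Proof of theorem \ref{thm:A}.] --- Let $\Psi(y)=\int_{A_{G'}^\infty}\overline{K_f(g,ay)}\,da$. This function and its derivatives decrease rapidly on $[G]_\flat$, so $\Psi\in\mathcal C$. Its integral over $[G']^1$ is $\overline{J(g,f)}$. By lemma \ref{lem:cutoff},
\begin{equation}\label{eq:approx}
\overline{J(g,f)}=\int_{[G']^1}\beta(\om/X)\Psi+O(X^{-q}).
\end{equation}

For $\la\in i\bgo_P^G$, the inner product of $E(\ph,\la)$ with $\Psi$ is $E(g,I(\la,f)\ph,\la)$. So Langlands' spectral decomposition gives
\[
\beta(\om/X)\Psi=\sum_{P}|\pc^G(M)|^{-1}\sum_\oo\int_{i\bgo_P^G}\beta(\om(\oo,\la)/X)\,E(a_{P,\oo}(\la),\la)\,d\la .
\]
By \eqref{eq:Muller} the sum is finite, and the integrands have compact support. We apply lemma \ref{lem:limit} to the left-hand side and proposition \ref{prop:packet} to each term on the right. Since $\om(w\oo,w\la)=\om(\oo,\la)$, we obtain
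\begin{equation}\label{eq:sum}
\int_{[G']^1}\beta(\om/X)\Psi=\sum_{R\in\rc}\frac1{n_R}\sum_P|\pc^G(M)|^{-1}\sum_{w\in W(P;R)}I(R_w,R),
\end{equation}
where, for $P_1\subset R$,
\[
I(P_1,R)=\sum_\oo\int_{i\bgo_{P_1}^R}\beta(\om(\oo,\la)/X)\,p^R_{P_1,\oo}(\la)\,d\la .
\]

By \eqref{eq:FE}, the number $I(P_1,R)$ depends only on the $M_R$-conjugacy class of the Levi factor $M_1$ of $P_1$. Fix such a class, and let $W_1=W^R(P_1,P_1)$. This group acts freely on $\pc^G(M_1)$ and on $\pc^{M_R}(M_1)$. The pairs $(P,w)$ in \eqref{eq:sum} that lead to this class correspond, through $wPw^{-1}$, to the orbits on $\pc^G(M_1)$. So their total weight is $1/|W_1|$. The standard parabolic subgroups of $R$ with Levi factor in the class correspond to the orbits on $\pc^{M_R}(M_1)$. With the weight $|\pc^{M_R}(M_1)|^{-1}$ each, they also have total weight $1/|W_1|$.

Hence \eqref{eq:sum} equals $\sum_R\sum_{P\subset R}c_P^R\,I(P,R)$. By theorem \ref{thm:P=J}, only the elliptic $P$ contribute. The theorem now follows from \eqref{eq:approx} and \eqref{eq:J=p} by complex conjugation.\hfill$\square$
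\end{paragr}

\begin{paragr}[Proof of theorem \ref{thm:B}.] --- Let $G$ be any group with property (B). By proposition \ref{prop:classical}, this includes the groups of the theorem. Proposition \ref{prop:bound} and \eqref{eq:Muller} give
\[
\sum_{(R,P,\oo)}\int_{i\bgo_P^R}|\Jc^R_{P,\oo}(g,f,\la)|\,d\la<\infty .
\]
We let $X\to+\infty$ in theorem \ref{thm:A} and conclude by dominated convergence.\hfill$\square$
\end{paragr}

\end{document}
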